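\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\om}{\omega}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\re}{{\restriction}}
\newcommand{\Fraisse}{Fra\"{\i}ss\'e}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\osc}{osc}

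\begin{document}

\title[Finite big Ramsey degrees and finite rank]{Fra\"{\i}ss\'e structures with finite big Ramsey degrees: finite rank and a dichotomy at SOP$_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\om$-categorical \Fraisse\ structure with finite big Ramsey degrees has finite thorn rank, and either is supersimple of finite SU-rank or has SOP$_3$. The ranks are bounded by an explicit function of the big Ramsey degree of quadruples. Nothing is assumed about the arity of the language or the form of amalgamation. It follows that a stable $\om$-categorical \Fraisse\ structure has finite big Ramsey degrees if and only if it is interpretable in the rational order. The proofs rest on one oscillation theorem, which turns iterated limits of types into colorings that take many colors on every subcopy.
\end{abstract}

\maketitle
\tableofcontents

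\section{Introduction}\label{sec.intro}

This paper concerns the question of which \Fraisse\ structures have finite big Ramsey degrees. Coulson, Dobrinen, and Patel \cite{CDP} gave sufficient conditions, SDAP$^+$ and LSDAP$^+$, for languages of arity at most two. Here we prove necessary conditions, which apply to all $\om$-categorical structures.

The subject begins with the following theorem.

\begin{thm}[Ramsey, \cite{Ramsey}]
For every $n\ge 1$, every finite coloring of the $n$-element subsets of $\om$ is constant on the $n$-element subsets of some infinite set.
\end{thm}

Let $\bK$ be a countably infinite structure. A \emph{subcopy} of $\bK$ is a substructure isomorphic to $\bK$. The \emph{big Ramsey degree} of a finite substructure $\bA$ is the least $T$, if there is one, such that every finite coloring of the copies of $\bA$ takes at most $T$ values in some subcopy. If it exists for every $\bA$, then $\bK$ has \emph{finite big Ramsey degrees}. The terminology is due to Kechris, Pestov, and Todorcevic \cite{KPT}, and the problem of determining the structures with this property is Problem 6.1 in Dobrinen's survey \cite{DobICM}.

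Positive results include the rationals (Laver and Devlin \cite{Devlin}), the Rado graph \cite{Sauer}, the triangle-free Henson graph \cite{DobH3}, the finitely constrained binary free amalgamation classes \cite{Zucker}, and the unrestricted structures of higher arity \cite{Braunfeld}. Negative results include the pseudotree \cite{CEW}, the atomless Boolean algebra \cite{Bartosova}, and a finitely constrained ternary free amalgamation class \cite{Hu}. Each of these negative results uses a coloring designed for the structure at hand. Hubi\v{c}ka and Kone\v{c}n\'y note in \cite{HK} that no dividing line for the finiteness of big Ramsey degrees had been suggested.

We show that finiteness of big Ramsey degrees strongly restricts the position of a structure in Shelah's classification theory. Write $T_n(\bK)$ for the big Ramsey degree for colorings of all $n$-tuples (Definition \ref{defn.Tn}). The model-theoretic terms are recalled in Section \ref{sec.background}.

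\begin{thm}\label{thm.main}
Let $\bK$ be an $\om$-categorical \Fraisse\ structure with finite big Ramsey degrees, and let $T=T_4(\bK)$.
\begin{enumerate}
\item The thorn rank of $\bK$ is finite, and is less than $(T+2)^{T+2}$.
\item Either $\bK$ has SOP$_3$, or $\bK$ is supersimple of SU-rank less than $(T+2)^{T+2}$.
\end{enumerate}
\end{thm}

Thus, among $\om$-categorical structures with finite big Ramsey degrees, the properties supersimple, simple, NSOP$_1$, and NSOP$_3$ all coincide. One cannot replace SOP$_3$ by SOP$_4$: the triangle-free Henson graph has finite big Ramsey degrees and is neither simple nor SOP$_4$ \cite{DobH3,Sh500}. Nor is there an absolute bound on the rank, as the nested convex equivalence relations $(\bQ_{\bQ})_n$ of \cite{CDP} show.

For stable structures we obtain a complete answer.

\begin{thm}\label{thm.stable}
For a stable $\om$-categorical \Fraisse\ structure $\bK$, the following are equivalent.
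\begin{enumerate}
\item $\bK$ has finite big Ramsey degrees.
\item $\bK$ is $\om$-stable and all its strongly minimal sets are disintegrated.
\item $\bK$ is interpretable in $(\bQ,<)$.
\end{enumerate}
\end{thm}

Both theorems come from a bound on the height of certain configurations, which we call \emph{towers} (Definition \ref{defn.tower}). Roughly, a tower of height $t+1$ is a sequence of towers of height $t$, each lying inside a member of one definable family of sets, whose limit lies inside no member of that family. Let $h_k(\bK)$ be the supremum of the heights of towers of $k$-tuples.

\begin{thm}[Oscillation Theorem]\label{thm.osc}
Let $\bK$ be an $\om$-categorical \Fraisse\ structure and $k\ge 1$. If $T=T_{2k+2}(\bK)$ is finite, then $h_k(\bK)<(T+2)^{T+2}$.
\end{thm}

We now compare these results with earlier work. Theorem \ref{thm.main} recovers the failure of finite big Ramsey degrees for the pseudotree and the atomless Boolean algebra, although \cite{CEW} and \cite{Bartosova} give more precise information on which substructures are responsible. Theorem \ref{thm.osc} also applies to structures of rank one. In Section \ref{sec.examples} we use it to show that generic families of equivalence relations, linear orders, or triangle-free graphs have infinite big Ramsey degrees. Conant \cite{Conant} proved a dichotomy between simplicity and SOP$_3$ under a different hypothesis, namely for modular free amalgamation theories.

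Counting oscillations is a method of Todorcevic \cite{Todorcevic}. It was applied to big Ramsey degrees in \cite{CEW} and \cite{Bartosova}, and by Hubi\v{c}ka, Kone\v{c}n\'y, Todorcevic, and Zucker \cite{HKTZ} to hypergraphs with infinitely many edge labels. In our setting the structure supplies no preferred sequence of labels to count along. We therefore attach to each tuple the least witnesses of \emph{all} formulas. Most of these witnesses cannot be controlled inside a given subcopy. The main point of the proof is that, however they behave, one of two fixed colorings takes all its values.

Our conditions are necessary but not sufficient (Remark \ref{rem.converse}), so outside the stable case we do not obtain a characterization.

\section{Big Ramsey degrees, and brief background from model theory}\label{sec.background}

Throughout, $\bK$ is an $\om$-categorical \Fraisse\ structure: a countably infinite homogeneous structure in a countable relational language, with finitely many isomorphism types of substructures of each finite size. Its universe $K$ is $\om$. The theory of $\bK$ eliminates quantifiers, so every subcopy $\bJ$ is an elementary substructure. Any countable $\om$-categorical structure takes this form once its definable relations are named.

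Fix a sufficiently saturated and strongly homogeneous elementary extension $\MM$ of $\bK$. A subcopy $\bJ$ is $\om$-saturated. Hence every countable subset of $\MM$ can be moved into $J$ by an automorphism of $\MM$. Letters $a,b,c,x,y,z$ may denote finite tuples.

\begin{defn}\label{defn.Tn}
Let $T_n(\bK)$ be the least $T$ such that every finite coloring of $K^n$ takes at most $T$ values on $J^n$ for some subcopy $\bJ$. If there is no such $T$, put $T_n(\bK)=\infty$.
\end{defn}

The structure $\bK$ has finite big Ramsey degrees if and only if every $T_n(\bK)$ is finite. One direction is immediate. For the other, given a coloring of $K^n$, color each set of size at most $n$ by the set of colors of the $n$-tuples with that range. Each such set has at most $n^n$ members. Now pass to a subcopy once for each of the finitely many isomorphism types of size at most $n$.

We use the rank of Cherlin and Hrushovski, in the form given by Simon \cite[Section 2]{Simon}. As noted there, it agrees with thorn rank in $\om$-categorical structures. Only its finite values are needed.

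\begin{defn}\label{defn.rank}
Let $D\subseteq K^k$ be definable with parameters. Then $\rk(D)\ge 0$ if $D$ is nonempty. Further, $\rk(D)\ge d+1$ if there are $m<\om$ and a uniformly definable family of subsets of $D$ such that the family has infinitely many distinct members, each member has rank at least $d$, and any $m$ distinct members have empty intersection. The rank of $\bK$ is $\rk(K)$.
\end{defn}

\begin{defn}[Shelah, \cite{Sh500}]
$\bK$ has \emph{SOP$_3$} if there are a formula $R(w,w')$ and tuples $c_i$ $(i<\om)$ in $\MM$ such that $R(c_i,c_j)$ holds for $i<j$, while $R(w,w')\wedge R(w',w'')\wedge R(w'',w)$ is inconsistent. Otherwise $\bK$ is \emph{NSOP$_3$}.
\end{defn}

\begin{fact}[see \cite{Shelah,Kim}]\label{fact.simple}\
\begin{enumerate}
\item A theory is not simple if and only if there are a formula $\varphi(x,y)$ and tuples $b_\nu$ $(\emptyset\ne\nu\in\om^{<\om})$ such that $\{\varphi(x,b_{\eta\re i}):i\ge 1\}$ is consistent for each $\eta\in\om^\om$, and $\varphi(x,b_{\nu j})\wedge\varphi(x,b_{\nu j'})$ is inconsistent for all $\nu$ and all $j\neq j'$.
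\item In a simple theory, forking is symmetric and coincides with dividing, and every type, also in infinitely many variables, has a Morley sequence. If $\theta(a,y)$ divides over $A$, then $\{\theta(a_j,y):j<\om\}$ is inconsistent for every Morley sequence $(a_j)_{j<\om}$ in $\tp(a/A)$ \textup{(Kim's lemma)}.
\end{enumerate}
\end{fact}

Here juxtaposition of indices denotes concatenation. In a simple theory, $\SU(a/A)\ge d+1$ means that for some finite tuple $b$, the type $\tp(a/Ab)$ forks over $A$ and $\SU(a/Ab)\ge d$. The SU-rank of $\bK$ is the supremum of the ranks of its $1$-types. If it is finite, then $\bK$ is supersimple. Stable theories are simple, and stable supersimple theories are superstable.

\begin{fact}\label{fact.stable}
Let $\bK$ be $\om$-categorical. Strongly minimal sets are taken in $\bK^{\mathrm{eq}}$, with parameters.
\begin{enumerate}
\item \textup{(Lachlan, \cite{Lachlan74})} If $\bK$ is superstable, then it is $\om$-stable.
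\item \textup{(Zilber; Cherlin, Harrington, and Lachlan, see \cite{CHL})} If $\bK$ is $\om$-stable, then a strongly minimal set which is not disintegrated has the geometry of an affine or projective space over a finite field. In that case $\bK$ interprets, with parameters, an infinite vector space over a finite prime field.
\item \textup{(Lachlan, \cite{Lachlan87})} If $\bK$ is $\om$-stable and all its strongly minimal sets are disintegrated, then $\bK$ is interpretable in $(\bQ,<)$.
\end{enumerate}
\end{fact}

An \emph{$m$-box} in $\om^d$ is a product of $d$ sets of size $m$. The \emph{product Ramsey theorem} states that for every finite coloring of $[\om]^{e_1}\times\dots\times[\om]^{e_d}$ and every $m$, there are sets $I_1,\dots,I_d$ of size $m$ such that the coloring is constant on $[I_1]^{e_1}\times\dots\times[I_d]^{e_d}$.

\section{Lower bounds for big Ramsey degrees}\label{sec.osc}

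This section contains the proof of Theorem \ref{thm.osc}. We define towers, then the two colorings, and then show that a tall tower makes one of the colorings surjective in each subcopy.

\subsection{Towers}

Let $\theta(x,y)$ be a formula with parameters in $\MM$, where $x$ has length $k$ and $y$ is a nonempty tuple. An ultrafilter $\cU$ on $\MM^k$ \emph{represents} $\theta$ if $\theta(\MM,c)\in\cU$ for some tuple $c$ in $\MM$. The word is borrowed from the fundamental order of Lascar and Poizat \cite{LP}. Given ultrafilters $\cW_j$ $(j<\om)$ on $\MM^k$ and an ultrafilter $\cV$ on $\om$, let
\[
\lim_{j\to\cV}\cW_j=\{X\subseteq \MM^k:\{j:X\in\cW_j\}\in\cV\}.
\]

\begin{defn}\label{defn.tower}
A \emph{tower of $k$-tuples of height $t$} consists of tuples $a_\eta\in\MM^k$ for $\eta\in\om^t$, called its \emph{leaves}, together with an ultrafilter $\cV_\nu$ on $\om$ and a formula $\theta_\nu(x,y_\nu)$ with parameters for each $\nu\in\om^{<t}$, subject to the following. For $\eta\in\om^t$ let $\cU_\eta$ be the principal ultrafilter at $a_\eta$, and for $\nu\in\om^{<t}$ let $\cU_\nu=\lim_{j\to\cV_\nu}\cU_{\nu j}$. Then for every $\nu\in\om^{<t}$,
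\begin{enumerate}
\item $\cU_{\nu j}$ represents $\theta_\nu$ for $\cV_\nu$-almost all $j$;
\item $\cU_\nu$ does not represent $\theta_\nu$.
\end{enumerate}
We call $\cU_\emptyset$ the \emph{root} of the tower. The supremum of the heights of towers of $k$-tuples is $h_k(\bK)$.
\end{defn}

A tower of height $0$ is a single tuple. The part of a tower above a node is a tower, and automorphisms of $\MM$ carry towers to towers. Suppose that $\cW_j$ $(j<\om)$ are roots of towers of height $t$, and that some formula is represented by $\cV$-almost all $\cW_j$ but not by $\lim_{j\to\cV}\cW_j$. Then these towers combine into a tower of height $t+1$.

\subsection{Two colorings}

Fix $k\geq 1$ and $r\ge 2$. List all formulas $\theta(x,y)$ with parameters in $K$, where $y$ ranges over nonempty tuples of variables, as $\varphi_n(x,y_n)$, $n<\om$. For each $n$, list $K^{|y_n|}$ as $c_{n,1},c_{n,2},\dots$. For $a\in K^k$ define
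\[
F_n(a)=\min\{m\ge 1:\bK\models\varphi_n(a,c_{n,m})\},
\]
with $F_n(a)=0$ if there is no such $m$.

A \emph{run} of a finite word is a maximal block of equal consecutive letters. For finite sets $A,A'\subseteq\om$, list $A\mathbin{\triangle}A'$ in increasing order and record which of its elements lie in $A$. Let $\osc(A,A')$ be the number of runs of the resulting word.

Let $a,a'\in K^k$ and $u,v\in K=\om$. The first coloring is
\[
\chi_1(a,a',u)=\osc\bigl(\{F_n(a):n<u\},\{F_n(a'):n<u\}\bigr)\bmod r .
\]
For the second, put
\[
G_{a,v}(n)=\max\bigl(\{0\}\cup\{F_i(a):i\le n\text{ and }F_i(a)<v\}\bigr).
\]
List the signs of $G_{a,v}(n)-G_{a',v}(n)$ for $n=0,\dots,u-1$, and delete the zeros. Let $\chi_2(a,a',u,v)$ be the number of runs of the resulting word, modulo $r$.

\begin{thm}[Persistence]\label{thm.persist}
Suppose there is a tower of $k$-tuples of height $t=(r+1)^{r+1}$. Then for every subcopy $\bJ$ of $\bK$, one of $\chi_1$ and $\chi_2$ takes all $r$ values on tuples from $J$.
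\end{thm}

For the rest of this section, fix such a tower and a subcopy $\bJ$. Choose a witness $c$ for each instance of representation in Definition \ref{defn.tower}(1). The leaves, the parameters of the $\theta_\nu$, and these witnesses form a countable set. After applying an automorphism of $\MM$, we may assume that they all lie in $J$.

\subsection{Settling times}

For $\nu\in\om^{\le t}$, let $F_n(\nu)=m$ if $\{a\in K^k:F_n(a)=m\}\in\cU_\nu$, and let $F_n(\nu)=\infty$ if there is no such $m<\om$. In particular, $F_n(\eta)=F_n(a_\eta)$ is finite for $\eta\in\om^t$.

Given $|\nu|\le\ell\le t$, we say that a property holds for \emph{almost all} $\mu\supseteq\nu$ of length $\ell$ if it holds of $\mu=\nu j_1j_2\cdots$ for $\cV_\nu$-almost all $j_1$, for $\cV_{\nu j_1}$-almost all $j_2$, and so on. This defines an ultrafilter on the extensions of $\nu$ of length $\ell$. A set belongs to $\cU_\nu$ if and only if it belongs to $\cU_\mu$ for almost all such $\mu$. Consequently, for each $n$ and each $M<\om$, almost all such $\mu$ satisfy
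\begin{equation}\label{eq.cont}
\begin{aligned}
F_n(\mu)&=F_n(\nu) &&\text{if }F_n(\nu)<\infty,\\
F_n(\mu)&>M &&\text{if }F_n(\nu)=\infty.
\end{aligned}
\end{equation}

Define the \emph{settling time} $\tau_n(\nu)$ to be the least $\ell\in[|\nu|,t]$ such that $F_n(\mu)<\infty$ for almost all $\mu\supseteq\nu$ of length $\ell$. By \eqref{eq.cont}, the same then holds at all greater lengths. Note that $\tau_n(\nu)=|\nu|$ if and only if $F_n(\nu)$ is finite.

\begin{lem}\label{lem.tau}
Let $\nu\in\om^{\le t}$.
\begin{enumerate}
\item If $n<\om$ and $|\nu|\le\ell\le t$, then $\tau_n(\mu)=\max(\tau_n(\nu),\ell)$ for almost all $\mu\supseteq\nu$ of length $\ell$.
\item If $|\nu|<t$, then $\tau_n(\nu)=|\nu|+1$ for some $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\ell\le\ell'\le t$. By the iterated definition of ``almost all'', we have $\tau_n(\nu)\le\ell'$ if and only if $\tau_n(\mu)\le\ell'$ for almost all $\mu\supseteq\nu$ of length $\ell$. There are finitely many $\ell'$, so (1) follows.

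(2) Take $n$ with $\varphi_n=\theta_\nu$. For almost all $j$, the ultrafilter $\cU_{\nu j}$ contains $\theta_\nu(\MM,c_{n,m})$ for some $m$, because the witnesses lie in $K$. Then $1\le F_n(\nu j)\le m$. By \eqref{eq.cont}, $F_n(\nu)\ne 0$. If $F_n(\nu)=m'$ with $1\le m'<\om$, then $\theta_\nu(\MM,c_{n,m'})\in\cU_\nu$, contrary to Definition \ref{defn.tower}(2). So $F_n(\nu)=\infty$ and $\tau_n(\nu)=|\nu|+1$.
\end{proof}

Let $S(\nu)=\{\tau_n(\nu):n<\om\}\setminus\{|\nu|\}$. There are only finitely many possibilities for this set. Hence there are sets $S_0,\dots,S_t$ such that almost all $\eta\in\om^t$ satisfy $S(\eta\re\ell)=S_\ell$ for every $\ell\le t$. Call a node $\nu$ \emph{typical} if almost all $\eta\supseteq\nu$ of length $t$ have this property. The empty node is typical. If $\nu$ is typical, then $S(\nu)=S_{|\nu|}$, and almost all extensions of $\nu$ of any given length are typical.

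The proof now divides according to the sizes of the sets $S_\ell$.

\subsection{The two cases}

\begin{lem}\label{lem.wide}
If $|S_\ell|\ge r$ for some $\ell$, then $\chi_1$ takes all values on tuples from $J$.
\end{lem}

\begin{proof}
Let $\nu$ be a typical node of length $\ell$. Choose $u\in J$ so large that $\{\tau_n(\nu):n<u\}\setminus\{\ell\}$ has at least $r$ elements, and list them as $\ell_1<\dots<\ell_q$. Put $\ell_0=\ell$ and $N_i=\{n<u:\tau_n(\nu)=\ell_i\}$ for $i\le q$.

We build a chain $\nu=\mu_0\subset\mu_1\subset\dots\subset\mu_q$ such that $|\mu_i|=\ell_i$ and $\tau_n(\mu_i)=\max(\tau_n(\nu),\ell_i)$ for all $n<u$. Thus, for $n<u$, the value $F_n(\mu_i)$ is finite exactly when $n\in N_0\cup\dots\cup N_i$. Given $\mu_{i-1}$ and any $M<\om$, Lemma \ref{lem.tau}(1) and \eqref{eq.cont} let us choose $\mu_i$ so that, in addition, the values $F_n(\mu_{i-1})$ for $n\in N_0\cup\dots\cup N_{i-1}$ are unchanged and the new values $F_n(\mu_i)$ for $n\in N_i$ exceed $M$.

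Build two such chains from $\nu$, interleaving their $2q$ steps in any order. At each step, take $M$ above all the finite values with index $n<u$ obtained so far in either chain. Then use \eqref{eq.cont} to extend the two final nodes to length $t$ without changing any $F_n$ with $n<u$. Let $a,a'\in J^k$ be the corresponding leaves.

The values indexed by $N_0$ are common to $a$ and $a'$. Each of the $2q$ steps contributes a nonempty set of values to one side, lying above all earlier values. So
\[
\osc\bigl(\{F_n(a):n<u\},\{F_n(a'):n<u\}\bigr)
\]
is the number of runs in the chosen interleaving. This can be any number from $2$ to $2q$. Since $2q-1\ge r$, every residue modulo $r$ occurs.
\end{proof}

\begin{lem}\label{lem.narrow}
If $|S_\ell|<r$ for every $\ell$, then $\chi_2$ takes all values on tuples from $J$.
\end{lem}

\begin{proof}
Put $s=r+1$. We first find levels $0=\ell_0<\ell_1<\dots<\ell_s\le t$ with
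\begin{equation}\label{eq.gap}
S_{\ell_i}\cap(\ell_{i+1},\ell_s]=\emptyset\qquad(i<s).
\end{equation}
Start with the integer interval $(\ell_0,e_0]=(0,t]$, of length $(r+1)^s$. Given $(\ell_i,e_i]$ of length $(r+1)^{s-i}$ with $i<s$, cut it into $r+1$ consecutive intervals of equal length. One of the last $r$ pieces misses $S_{\ell_i}$; call it $(\ell_{i+1},e_{i+1}]$. The intervals are nested, so \eqref{eq.gap} holds.

Let $\mu$ be a typical node of length $\ell_i$, where $i<s$. Call $n$ \emph{live at $\mu$} if $\ell_i<\tau_n(\mu)\le\ell_s$. By Lemma \ref{lem.tau}(2) there is a live index. Let $n(\mu)$ be the least one.

\begin{claim}
Let $\mu$ be typical of length $\ell_i$, where $i+1<s$, and let $M,N<\om$. There is a typical $\mu^+\supseteq\mu$ of length $\ell_{i+1}$ such that
\begin{enumerate}
\item[(a)] $F_n(\mu^+)=F_n(\mu)$ for all $n<n(\mu)$, whether this value is finite or not;
\item[(b)] $M<F_{n(\mu)}(\mu^+)<\infty$;
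\item[(c)] $n(\mu^+)>N$.
\end{enumerate}
\end{claim}

In fact almost all $\mu^+$ work. By Lemma \ref{lem.tau}(1), we may require $\tau_n(\mu^+)=\max(\tau_n(\mu),\ell_{i+1})$ for all $n\le\max(N,n(\mu))$. For each such $n$, by \eqref{eq.gap}, either $\tau_n(\mu)\le\ell_{i+1}$ or $\tau_n(\mu)>\ell_s$. In both cases $n$ is not live at $\mu^+$, which gives (c). The index $n(\mu)$ falls under the first case and $F_{n(\mu)}(\mu)=\infty$, so \eqref{eq.cont} gives (b). If $n<n(\mu)$, then either $F_n(\mu)$ is finite and \eqref{eq.cont} applies, or $\tau_n(\mu)>\ell_s$ and $F_n(\mu)=F_n(\mu^+)=\infty$. This gives (a) and proves the Claim.

Fix $p$ with $1\le p\le r$. We choose typical nodes $\mu_0,\dots,\mu_{p+1}$ and elements $u_0,\dots,u_p\in J$ such that $|\mu_i|=\ell_{\lceil i/2\rceil}$ and, writing $n_i=n(\mu_i)$,
\[
n_0<u_0<n_1<u_1<\dots<u_p<n_{p+1}.
\]
Since $\lceil (p+1)/2\rceil<s$, the Claim is available at each step. Let $\mu_0=\emptyset$, choose $u_0\in J$ above $n_0$, and obtain $\mu_1$ from $\mu_0$ by the Claim with $N=u_0$. For $i=0,\dots,p-1$, choose $u_{i+1}\in J$ above $n_{i+1}$ and let
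\[
M_i=\max\bigl(\{0\}\cup\{F_n(\mu_{i+1}):n<n_{i+1},\ F_n(\mu_{i+1})<\infty\}\bigr).
\]
Obtain $\mu_{i+2}$ from $\mu_i$ by the Claim with $M=M_i$ and $N=u_{i+1}$.

This produces an even chain $\mu_0\subset\mu_2\subset\cdots$ and an odd chain $\mu_0\subset\mu_1\subset\mu_3\subset\cdots$, whose last nodes are $\mu_p$ and $\mu_{p+1}$ in some order. By (a), the values $F_n(\mu_i)$ with $n<n_i$ are unchanged at all later nodes of a chain through $\mu_i$.

Put $u=u_{p-1}$. Choose $v\in J$ above all finite values $F_n(\mu_p)$ and $F_n(\mu_{p+1})$ with $n<u$. By \eqref{eq.cont}, extend these two nodes to length $t$ so that, for $n<u$, finite values are unchanged and infinite values become greater than $v$. Let $a$ be the leaf above the even chain and $a'$ the leaf above the odd chain. For $n<u$, the functions $G_{a,v}$ and $G_{a',v}$ then take into account exactly those values which are finite at the last node of the respective chain.

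For $n<n_0$, both chains have the values of $\mu_0$, so $G_{a,v}(n)=G_{a',v}(n)$. Now let $i<p$ be even and $n_i\le n<\min(n_{i+1},u)$. By (b),
\[
G_{a,v}(n)\ \ge\ F_{n_i}(\mu_{i+2})\ >\ M_i\ \ge\ G_{a',v}(n).
\]
For odd $i<p$ the same holds with $a$ and $a'$ exchanged. Since $n_{p-1}<u<n_p$, the word of nonzero signs has exactly $p$ runs. Thus $\chi_2(a,a',u,v)=p\bmod r$.
\end{proof}

Lemmas \ref{lem.wide} and \ref{lem.narrow} prove Theorem \ref{thm.persist}.

\begin{proof}[Proof of Theorem \ref{thm.osc}]
Let $r=T+1$. If $h_k(\bK)\ge(T+2)^{T+2}$, then there is a tower of height exactly $(r+1)^{r+1}$. By Theorem \ref{thm.persist}, the finite coloring
\[
(a,a',u,v)\mapsto\bigl(\chi_1(a,a',u),\chi_2(a,a',u,v)\bigr)
\]
of $K^{2k+2}$ takes at least $T+1$ values on every subcopy, a contradiction.
\end{proof}

\section{Finite rank, the dichotomy, and stable structures}\label{sec.rank}

In this section we build towers from three sources: thorn rank, SU-rank, and the failure of simplicity in the absence of SOP$_3$. We then deduce Theorems \ref{thm.main} and \ref{thm.stable}.

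\begin{prop}\label{prop.rank}
If $D\subseteq K^k$ is definable and $\rk(D)\ge d$, then there is a tower of height $d$ with all leaves in $D$.
\end{prop}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let the family $\{\psi(K,e):e\in E\}$ and the number $m$ witness $\rk(D)\ge d+1$. Consider the same family in $\MM$; any $m$ distinct members still have empty intersection. Choose pairwise distinct members $X_j$ $(j<\om)$ defined over $K$, and for each $j$ a tower of height $d$ with leaves in $X_j$ and root $\cW_j$. Let $\cV$ be a nonprincipal ultrafilter on $\om$ and $\cU=\lim_{j\to\cV}\cW_j$.

Fewer than $m$ distinct members of the family in $\MM$ belong to $\cU$. List them as $Y_1,\dots,Y_q$, where $q\ge 0$. Let $\theta(x;y_0,\dots,y_q)$ say that the $y_i$ lie in $E$, that the sets $\psi(\cdot,y_i)$ are pairwise distinct, and that $x$ belongs to all of them. Then $\cU$ does not represent $\theta$. For $\cV$-almost all $j$, the sets $X_j,Y_1,\dots,Y_q$ are distinct and belong to $\cW_j$, so $\cW_j$ represents $\theta$. The towers therefore combine into one of height $d+1$.
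\end{proof}

\begin{prop}\label{prop.SU}
Suppose $\bK$ is simple, $A$ is finite, and $\SU(a/A)\ge d$. Then there is a tower of height $d$ all of whose leaves realize $\tp(a/A)$.
\end{prop}

\begin{proof}
We use induction on $d$. Suppose $\SU(a/A)\ge d+1$, and choose $b$ such that $\tp(a/Ab)$ forks over $A$ and $\SU(a/Ab)\ge d$. By symmetry, there is a formula $\theta(x,y)$ over $A$ such that $\theta(a,b)$ holds and $\theta(a,y)$ divides over $A$.

There is an $m$ such that, for every Morley sequence $(a_j)$ in $\tp(a/A)$, any $m$ of the formulas $\theta(a_j,y)$ are inconsistent. Indeed, being the first $n$ terms of such a sequence is an $A$-invariant condition, and so it is $A$-definable by $\om$-categoricity. If there were no such $m$, compactness would give a Morley sequence contradicting Kim's lemma.

By induction, there is a tower of height $d$ whose leaves $a_\sigma$ $(\sigma\in\om^d)$ realize $\tp(a/Ab)$. In particular $\theta(a_\sigma,b)$ holds for all $\sigma$. Take a Morley sequence $\bigl(b^j,(a^j_\sigma)_\sigma\bigr)_{j<\om}$ in the type of $\bigl(b,(a_\sigma)_\sigma\bigr)$ over $A$. By applying automorphisms, we obtain for each $j$ a tower with leaves $a^j_\sigma$ and with the same ultrafilters $\cV_\nu$ as the original. Its root $\cW_j$ contains $\theta(\MM,b^j)$.

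Let $\cV$ be nonprincipal, and suppose $\theta(\MM,c)\in\lim_{j\to\cV}\cW_j$. Then there are $m$ indices $j$ for each of which $\theta(a^j_\sigma,c)$ holds for almost all $\sigma$. The meaning of ``almost all $\sigma$'' does not depend on $j$, so a single $\sigma$ works for all $m$ indices. But $(a^j_\sigma)_{j<\om}$ is a Morley sequence in $\tp(a/A)$, which contradicts the choice of $m$. So the towers combine into one of height $d+1$.
\end{proof}

\begin{prop}\label{prop.SOP3}
If $\bK$ is NSOP$_3$ and not simple, then $h_k(\bK)=\infty$ for some $k$.
\end{prop}

\begin{proof}
Take $\varphi(x,y)$ and $(b_\nu)$ as in Fact \ref{fact.simple}(1), and let $k=|x|$. Write $y\perp z$ for the formula $\neg\exists x\,(\varphi(x,y)\wedge\varphi(x,z))$. For a finite sequence $\bar z$ of tuples, $y\perp\bar z$ means that $y\perp z$ for each term $z$ of $\bar z$.

Fix $t\geq 1$. For $\eta\in\om^t$, choose $a_\eta$ satisfying $\varphi(x,b_{\eta\re i})$ for $1\le i\le t$. Consider the array
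\[
\bigl((a_\eta,b_{\eta\re 1},\dots,b_{\eta\re t}):\eta\in\om^t\bigr).
\]
By the product Ramsey theorem and compactness, we may assume that it is \emph{indiscernible}: the type of its restriction to a finite product $I_1\times\dots\times I_t$, listed lexicographically, depends only on $|I_1|,\dots,|I_t|$. Passing to an indiscernible array preserves the conditions $\varphi(a_\eta,b_{\eta\re i})$, the conditions $b_{\nu j}\perp b_{\nu j'}$ for $j\ne j'$, and the fact that $b_{\eta\re i}$ depends only on $\eta\re i$, since these hold in every finite product.

Fix $\nu\in\om^{<t}$ and let $d=t-|\nu|-1$. For $(j,\sigma)\in\om\times\om^d$, abbreviate $a_{\nu j\sigma}$ to $a_{j,\sigma}$ and $b_{\nu j}$ to $b_j$. Say that $B\subseteq\om\times\om^d$ is \emph{covered away from $\bar z$} if there is $y\perp\bar z$ in $\MM$ such that $\varphi(a_{j,\sigma},y)$ holds for all $(j,\sigma)\in B$.

\begin{claim}
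There are $m<\om$ and a finite sequence $\bar z$ such that $b_j\perp\bar z$ for all $j$, and no $m$-box is covered away from $\bar z$.
\end{claim}

We first show that the Claim gives a tower of height $t$. Let every $\cV_\nu$ be one fixed nonprincipal ultrafilter. Let $\theta_\nu(x,y)$ be $\varphi(x,y)\wedge y\perp\bar z$, with $\bar z$ given by the Claim for $\nu$. Each $\cU_{\nu j}$ contains $\theta_\nu(\MM,b_j)$. A subset of $\om^{d+1}$ containing almost all points contains an $m$-box. (Choose $m$ first coordinates whose sections contain almost all points, intersect these sections, and use induction on $d$.) Hence $\cU_\nu$ does not represent $\theta_\nu$.

It remains to prove the Claim. Suppose it fails. Then the following holds.
\begin{enumerate}
\item[$(*)$] For all $n,m$ there is $N=N(n,m)$ with this property: if $B$ is an $N$-box with first factor $I$, and $\bar z$ has $n$ terms, and $b_j\perp\bar z$ for all $j\in I$, then some $m$-box inside $B$ is covered away from $\bar z$.
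\end{enumerate}
Indeed, suppose that for some $n,m$ there is a counterexample for each $N$. By indiscernibility we may take its box to be $\{0,\dots,N-1\}^{d+1}$. The conditions on $\bar z$ in the Claim are then finitely satisfiable, and so they are realized in $\MM$.

Next, for each $i<\om$ there is a tuple $z_i$ such that
\begin{equation}\label{eq.z}
z_i\perp b_j\ \text{ for all }j\le i,\qquad
\varphi(a_{j,\sigma},z_i)\ \text{ for all }j>i\text{ and all }\sigma.
\end{equation}
To see this, apply $(*)$ to $\bar z=(b_0,\dots,b_i)$ and a large box whose first factor lies above $i$. For each $m$, some $m$-box with first factor above $i$ is covered away from $(b_0,\dots,b_i)$. By indiscernibility, every such $m$-box is. Compactness now gives $z_i$.

Fix $n\ge 1$. Given $j_1<\dots<j_n<i_1<\dots<i_n$ and $\sigma\in\om^d$, ask whether $\{j_1,\dots,j_n\}\times\{\sigma\}$ is covered away from $(z_{i_1},\dots,z_{i_n})$. By the product Ramsey theorem, there is an $(N(n,n)+3n)$-box $I\times P$, with $I\subseteq\om$, on which the answer is constant. Let $i_1,\dots,i_n$ be the largest $n$ elements of $I$. By \eqref{eq.z}, we can apply $(*)$ to $(z_{i_1},\dots,z_{i_n})$ and a sub-box whose first factor lies below $i_1$. So the constant answer is yes.

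Fix $\sigma\in P$. Choose consecutive elements $e_1<\dots<e_n$ of $I$ with at least $n$ elements of $I$ on each side. For each $l\le n$, use the last $n$ elements of $I$ up to and including $e_l$, and the next $n$ elements of $I$. We obtain $y_l$ such that $\varphi(a_{e_{l'},\sigma},y_l)$ for $l'\le l$, and $y_l\perp z_{e_{l'}}$ for $l'>l$. Define
\[
R(xyz,\,x'y'z')\quad\text{to be}\quad \varphi(x,y')\wedge\varphi(x',z)\wedge y\perp z'.
\]
The tuples $c_l=(a_{e_l,\sigma},y_l,z_{e_l})$ satisfy $R(c_l,c_{l'})$ whenever $l<l'$. Since $n$ was arbitrary, compactness gives an infinite $R$-chain.

Finally, $R$ has no cycle of length three. If $R(xyz,x'y'z')$ and $R(x'y'z',x''y''z'')$ hold, then $x'$ satisfies both $\varphi(x',z)$ and $\varphi(x',y'')$. So $y''\perp z$ fails, and with it $R(x''y''z'',xyz)$. Thus $\bK$ has SOP$_3$, a contradiction. (This last step is a form of Shelah's criterion for SOP$_3$ in \cite{Sh500}.)
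\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Theorem \ref{thm.osc}, every $h_k(\bK)$ is finite and $h_1(\bK)<(T+2)^{T+2}$. Proposition \ref{prop.rank} gives (1). If $\bK$ is NSOP$_3$, then it is simple by Proposition \ref{prop.SOP3}, and its SU-rank is at most $h_1(\bK)$ by Proposition \ref{prop.SU}. This gives (2).
\end{proof}

For stable structures we need one more obstruction. It is the familiar oscillation of supports in a vector space.

\begin{lem}\label{lem.vector}
If $\bK$ interprets, with parameters, an infinite vector space over a finite prime field, then $\bK$ does not have finite big Ramsey degrees.
\end{lem}

\begin{proof}
Let $c$ be the tuple of parameters. Each $c'$ in $K$ with the same type as $c$ defines an infinite vector space $V_{c'}$ on a quotient of a set $D_{c'}\subseteq K^d$. For each $c'$, fix a basis of $V_{c'}$ indexed by $\om$. Given $r$, color a tuple $(c',a,a')$ with $a,a'\in D_{c'}$ by $\osc(A,A')\bmod r$, where $A$ and $A'$ are the supports of the vectors named by $a$ and $a'$. Give all other tuples the color $0$.

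A subcopy $\bJ$ contains some such $c'$. Since $\bJ$ is elementary, the vectors named by tuples from $J$ form an infinite subspace $W$ of $V_{c'}$. The vectors vanishing on a given finite set of coordinates form a subspace of finite index. Hence $W$ contains nonzero vectors $w_1,w_2,\dots$ such that the support of each lies entirely below that of the next. For any $p$, the supports of $\sum_{i\le p,\ i\text{ odd}}w_i$ and $\sum_{i\le p,\ i\text{ even}}w_i$ have oscillation $p$. So all $r$ colors occur in $\bJ$, and $T_{|c|+2d}(\bK)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.stable}]
Assume (1). As $\bK$ is stable, it is simple, so it has finite SU-rank by Theorem \ref{thm.osc} and Proposition \ref{prop.SU}. Hence it is superstable, and it is $\om$-stable by Fact \ref{fact.stable}(1). By Fact \ref{fact.stable}(2) and Lemma \ref{lem.vector}, its strongly minimal sets are disintegrated. This proves (2). Fact \ref{fact.stable}(3) shows that (2) implies (3).

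Assume (3), and identify $K$ with a definable quotient of a definable subset of $\bQ^d$. A subcopy $Q'$ of $(\bQ,<)$ is an elementary substructure, so the elements of $K$ named by tuples from $Q'$ form a subcopy of $\bK$. Pulling colorings back to $\bQ^{dn}$ gives $T_n(\bK)\le T_{dn}(\bQ,<)$. The latter is finite by the theorem of Laver and Devlin \cite{Devlin}.
\end{proof}

\section{Examples of \Fraisse\ structures with tall towers}\label{sec.examples}

We begin with examples governed by rank, and then turn to parametrized classes, where the rank can be one.

\begin{example}[Nested equivalence relations]
The structure $(\bQ_{\bQ})_n$ of \cite{CDP} is a dense linear order with $n$ nested convex equivalence relations. There are infinitely many classes of the coarsest relation, each class splits into infinitely many classes of the next finer one, and the finest classes are infinite. So its rank is at least $n+1$. It has finite big Ramsey degrees by \cite{CDP}. Theorem \ref{thm.main} shows that this hierarchy has no limit with finite big Ramsey degrees: no $\om$-categorical structure with finite big Ramsey degrees can carry such chains of every length, even if they are only definable with parameters.
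\end{example}

\begin{example}[Trees and Boolean algebras]
In the pseudotree, every cone contains an interval, and the cones branching off that interval form an infinite definable family of pairwise disjoint cones. By induction, every cone has rank at least $d$ for every $d$.

In the atomless Boolean algebra, let $0<b<c$. The fibers of the map $x\mapsto x\wedge b$ on $[0,c]$ form an infinite definable partition, and each fiber is in definable bijection with $[0,c\wedge\neg b]$. So again the rank is infinite. In both structures, $T_4=\infty$ by Proposition \ref{prop.rank} and Theorem \ref{thm.osc}.
\end{example}

Let $\cK$ be a \Fraisse\ class with disjoint amalgamation in a finite relational language. A member of the \emph{parametrized class} $\cK^{\mathrm{par}}$ has a finite universe partitioned by unary predicates into $P$ and $O$, and assigns to each $c\in P$ a structure from $\cK$ on $O$. These structures are recorded by giving each relation symbol one extra argument, for $c$. This is again a \Fraisse\ class with disjoint amalgamation \cite[Section 6]{CR}.

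\begin{prop}\label{prop.par}
Let $\bK$ be the limit of $\cK$. Suppose there are a formula $\theta(x,y)$ without parameters, a number $m$, and tuples $a_j,b_j$ $(j<\om)$ in $K$, with no repeated entries within or between them, such that $\theta(a_j,b_j)$ holds for all $j$ and any $m$ of the formulas $\theta(a_j,y)$ are inconsistent. Then the limit of $\cK^{\mathrm{par}}$ does not have finite big Ramsey degrees.
\end{prop}

\begin{proof}
We may take $\theta$ quantifier-free. Fix $t\ge 1$. Let $O$ consist of the entries, all distinct, of new tuples $a_\eta$ $(\eta\in\om^t)$ and $b_{\nu j}$ $(\nu\in\om^{<t}$, $j<\om)$, and let $P=\{c_\nu:\nu\in\om^{<t}\}$. For each $\nu$, disjoint amalgamation and compactness give a structure on $O$, with age contained in $\cK$, such that for every $\sigma$ the map $a_j\mapsto a_{\nu j\sigma}$, $b_j\mapsto b_{\nu j}$ $(j<\om)$ is an embedding. Assign this structure to $c_\nu$, and embed the result into the limit of $\cK^{\mathrm{par}}$.

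Let $\theta_\nu(x,y)$ say that $x$ and $y$ lie in $O$ and satisfy $\theta$ in the structure assigned to $c_\nu$. Let every $\cV_\nu$ be one fixed nonprincipal ultrafilter. Then $b_{\nu j}$ witnesses that $\cU_{\nu j}$ represents $\theta_\nu$. Every set in $\cU_\nu$ contains $a_{\nu j\sigma}$ for $m$ values of $j$ and a single $\sigma$. If these tuples satisfied a common instance of $\theta_\nu$, then by the homogeneity of $\bK$ the corresponding formulas $\theta(a_j,y)$ would be consistent. So $\cU_\nu$ does not represent $\theta_\nu$, and we have a tower of height $t$. Apply Theorem \ref{thm.osc}.
\end{proof}

\begin{example}
Proposition \ref{prop.par} applies, with $m=2$, to the following classes.
\begin{enumerate}
\item Equivalence relations, with $\theta$ the relation itself and the $a_j$ pairwise inequivalent.
\item Linear orders and partial orders, with $\theta(x_1x_2,y)$ the formula $x_1<y<x_2$ and the $a_j$ the endpoints of successive disjoint intervals in a chain.
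\item Triangle-free graphs, with $\theta(x_1x_2,y)$ saying that $y$ is adjacent to $x_1$ and $x_2$. Take $a_j=(p_j,q_j)$, join $p_j$ to $q_{j'}$ exactly when $j\neq j'$, and join $b_j$ to $p_j$ and $q_j$.
\end{enumerate}
The parametrized class in (3) has free amalgamation, so its limit has rank one \cite{Conant}. Hence Theorem \ref{thm.osc} is strictly stronger than the rank bound in Theorem \ref{thm.main}(1).
\end{example}

The following catalogue places these results beside the earlier ones. All structures in it are $\om$-categorical, and FBRD stands for finite big Ramsey degrees.

\begin{center}
\small
\begin{tabular}{|p{6.6cm}|c|l|}
\hline
\textbf{Structure} & \textbf{FBRD} & \textbf{Source}\\
\hline
$(\bQ,<)$ and $(\bQ_{\bQ})_n$ & yes & \cite{Devlin}, \cite{CDP}\\
\hline
Rado graph (supersimple) & yes & \cite{Sauer}\\
\hline
Triangle-free Henson graph (SOP$_3$) & yes & \cite{DobH3}\\
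\hline
Pseudotree, atomless Boolean algebra & no & \cite{CEW}, \cite{Bartosova}\\
\hline
Any structure of infinite thorn rank & no & Theorem \ref{thm.main}\\
\hline
Any NSOP$_3$ structure which is not supersimple & no & Theorem \ref{thm.main}\\
\hline
Any stable structure interpretable in $(\bQ,<)$ & yes & Theorem \ref{thm.stable}\\
\hline
Any other stable structure & no & Theorem \ref{thm.stable}\\
\hline
Parametrized equivalence relations, orders, and triangle-free graphs & no & Proposition \ref{prop.par}\\
\hline
\end{tabular}
\end{center}

\section{Concluding remarks and open problems}\label{sec.open}

\begin{rem}\label{rem.converse}
Bounded height does not imply finite big Ramsey degrees. Suppose $\bK$ is $\om$-stable. Each $\cU_\nu$ in a tower determines a type over $\MM$, which contains a formula of the same Morley rank and of Morley degree one. For almost all $j$, the type determined by $\cU_{\nu j}$ contains this formula and is a different type, so it has smaller Morley rank. Thus $h_k(\bK)$ is at most the Morley rank of $K^k$. An infinite vector space over a finite prime field therefore has every $h_k$ finite, while Lemma \ref{lem.vector} applies to it.
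\end{rem}

Other sources of infinite degrees are known in finite languages. Hu's example \cite{Hu} uses large antichains of ages of $1$-types, and Bodirsky, Hubi\v{c}ka, and Kone\v{c}n\'y \cite{BHK} show that even small Ramsey degrees can be infinite. Our results leave open the binary case of Dobrinen's problem.

\begin{question}[Dobrinen, \cite{DobICM}]
Does the limit of every finitely constrained disjoint amalgamation class in a finite binary language have finite big Ramsey degrees?
\end{question}

Theorem \ref{thm.main}(2) says nothing further about structures with SOP$_3$, such as ordered ones. There it is natural to ask for bounds on other ranks.

\begin{question}
Let $\bK$ be $\om$-categorical with finite big Ramsey degrees. If $\bK$ is NIP, must its dp-rank be finite? If $\bK$ is NTP$_2$, must its burden be finite?
\end{question}

Lastly, the size of our bound comes from the choice of levels in Lemma \ref{lem.narrow}, and we do not expect it to be optimal.

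\begin{problem}
Determine the largest possible rank of an $\om$-categorical \Fraisse\ structure $\bK$ as a function of $T_4(\bK)$. Decide whether finiteness of $T_2(\bK)$ already implies finite rank.
\end{problem}

\end{document}
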